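\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}[thm]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{note}[thm]{Notation}
\newtheorem{conv}[thm]{Convention}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\F{\mathbb F}
\def\Sph{\mathbf S}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Homeo}{Homeo}

\title{Torsion-free lattices and the topological Zimmer conjecture}
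\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every compact manifold $M$ and all large $m$, we exhibit a torsion-free congruence subgroup of $\SL(m,\Z)$ whose actions on $M$ by homeomorphisms all factor through finite groups. For $\R^n$ and $\Sph^{n-1}$ it suffices that $m\ge 4(n+1)^4$. We also exhibit torsion-free cocompact lattices with the same property. No smoothness and no invariant measure is assumed.

The obstruction is virtually abelian: for every compact $M$ there is a closed flat manifold whose fundamental group does not embed in $\Homeo(M)$.
\end{abstract}

\maketitle

\section{Introduction}

Zimmer's conjecture predicts that a lattice in a simple Lie group of large rank can act on a compact manifold of small dimension only through a finite quotient. For subgroups of finite index in $\SL(m,\Z)$, ``small'' should mean less than $m-1$. For smooth actions this is a theorem of Brown--Fisher--Hurtado \cite{BFH}; see Brown--Damjanovi\'c--Zhang \cite{BDZ} for $C^1$ actions. The topological version of the conjecture asks for the same conclusion for actions by homeomorphisms (see Fisher \cite{Fisher} and Weinberger \cite{Weinberger}). It is known in dimension one, by Witte \cite{Witte} and, for general lattices, by Deroin--Hurtado \cite{DH}.

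One approach in higher dimensions is through distortion. Unipotent elements of $\SL(m,\Z)$ are distorted, and Polterovich \cite{Polterovich} and Franks--Handel \cite{FH} used this to rule out smooth area-preserving actions on surfaces. Calegari--Freedman \cite{CF} showed that distortion by itself is no obstruction to a topological action, since every homeomorphism of a sphere is distorted, as strongly as one likes.

Another approach is through torsion. Mann--Su \cite{MS} bounded the rank of an elementary abelian $2$--group acting faithfully on a given closed manifold, and it follows that the full group $\SL(m,\Z)$ has only finite actions on that manifold when $m$ is large. Bridson--Vogtmann \cite{BV} obtained the sharp bound for spheres and acyclic manifolds; see Ye \cite{Ye} for a survey. These arguments concern finite subgroups, and say nothing about a torsion-free lattice. Indeed, Le Roux \cite{LeRoux} (for the plane) and Mann--Rosendal \cite{MR} (for any manifold of dimension at least two) ask for any finitely generated torsion-free group which does not act faithfully.

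In this paper we obtain the conclusion of the topological Zimmer conjecture for certain \emph{torsion-free} lattices, on an arbitrary compact manifold. For this purpose the obstruction has to be carried by a torsion-free group of integer matrices, and we find one which is virtually abelian. To our knowledge, no torsion-free lattice was previously known to have only finite actions by homeomorphisms on any manifold of dimension at least two. We do not prove the full conjecture: we choose the lattice within its commensurability class, and our bounds on the rank are not the conjectured ones.

\subsection{Statement of results}

\begin{note}
A \emph{manifold} is a nonempty second countable Hausdorff topological manifold. It may have boundary, and need not be compact, connected or orientable. Groups are discrete, and actions are by homeomorphisms. The letters $n,b$ denote positive integers.

Homology and cohomology have coefficients in $\F_2$. We write $b(M)$ for the total dimension of $H_*(M)$, and call $M$ \emph{acyclic} if $b(M)=1$. An action on $M$ is \emph{homologically trivial} if the induced action on $H_*(M)$ is trivial. It has \emph{type $(n,b)$} if $\dim M\le n$, and either $b(M)\le b$ or the action is homologically trivial. Thus all actions on a fixed compact manifold have a common type.

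A \emph{Bieberbach group} is a finitely generated, torsion-free, virtually abelian group.
\end{note}

Sections~\ref{sec2} and~\ref{sec3} develop a substitute for Smith theory. The group $\Z/2$ has a class in $H^1$ whose powers are all nonzero. A Bieberbach group can have a class in $H^1$ with as many nonzero powers as we please, and we show that on a manifold of small dimension this already constrains fixed sets. In Section~\ref{sec4} we arrange these constraints in a cycle, and obtain:

\begin{thmA}
For all $n,b$ there is a Bieberbach group with no faithful action of type $(n,b)$. Moreover, there is a Bieberbach group of rank at most $4(n+1)^4-2$ with no faithful action on an acyclic manifold of dimension at most $n$.
\end{thmA}

Each of these groups has a subgroup $\Z^k$ of finite index, which acts faithfully on every manifold of positive dimension.

In Section~\ref{sec5} we pass to congruence subgroups. The main result of the paper is:

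\begin{thmB}
For all $n,b$ and all sufficiently large $m$, there is a torsion-free congruence subgroup of $\SL(m,\Z)$ whose actions of type $(n,b)$ all have finite image. Moreover, if $m\ge4(n+1)^4$, there is a torsion-free congruence subgroup of $\SL(m,\Z)$ whose actions on $\Sph^{n-1}$, and on acyclic manifolds of dimension at most $n$, all have finite image.
\end{thmB}

For example, the proof gives a torsion-free congruence subgroup of $\SL(237,\Z)$ with only finite actions on $\Sph^2$ and on $\R^3$.

The argument does not depend on unipotent elements, and in Section~\ref{sec6} we apply it to other lattices, including cocompact ones.

\begin{thmC}
For all $n,b$ there is an integer $r$ with the following properties.
\begin{enumerate}
\item Every connected almost $\Q$--simple algebraic $\Q$--group of $\Q$--rank at least $r$ has a torsion-free arithmetic subgroup whose actions of type $(n,b)$ all have finite image.
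\item If $p,q\ge r$, then $\SO(p,q)$ has a torsion-free cocompact lattice whose actions of type $(n,b)$ all have finite image.
\end{enumerate}
\end{thmC}

\subsection{Acknowledgements}

Several steps adapt earlier ideas. Lemma~\ref{reversal} and Corollary~\ref{fixed} are higher dimensional versions of two observations of Le Roux \cite{LeRoux} about the Klein bottle group: its half-integer index in the plane, and the nesting of its fixed sets on the circle. The doubling in Section~\ref{doubling} is a mod $2$ relative of the acyclicity arguments of Mather \cite{Mather} and Baumslag--Dyer--Heller \cite{BDH}. The cyclic pattern of Section~\ref{sec4} is modelled on Higman's group \cite{Higman} and on Witte's argument \cite{Witte}. Lemma~\ref{selberg} is a form of a result of McReynolds \cite{McReynolds}.

\section{Bieberbach groups}\label{sec2}

\subsection{Basic definitions}\label{basic}

The \emph{rank} of a Bieberbach group $B$ is the rank $k$ of an abelian subgroup of finite index. We use the following classical facts; see Charlap \cite{Charlap}. The group $B$ is the fundamental group of a closed flat $k$--manifold, so $H^*(B)$ is finite dimensional. It embeds in $\Z^k\rtimes\GL(k,\Z)$ with finite linear part, and therefore in $\GL(k+1,\Z)$ and in $\SL(k+2,\Z)$.

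We identify $H^1(H)$ with $\Hom(H,\Z/2)$, and write the elements of $\Z/2$ as $0$ and $1$. For $\ell\in H^1(H)$, the symbol $\ell^r$ denotes the cup power.

\begin{defn}
Let $H<G$, let $\ell\in H^1(H)$, and let $s\in G$. We say that $H$ \emph{reverses $s$ through $\ell$} if for all $h\in H$,
$$hsh^{-1}=\begin{cases}s&\text{if }\ell(h)=0\\ s^{-1}&\text{if }\ell(h)=1.\end{cases}$$
A \emph{reversal} of a group with a preferred generating set is an automorphism $\sigma$ which takes each preferred generator to its inverse.
\end{defn}

Note that $\sigma^2=1$, and that $\ell\circ\sigma=\ell$ for every homomorphism $\ell$ to $\Z/2$.

\subsection{Examples}

\begin{exa}\label{bott}
Let $K_0$ be the trivial group, and let $\ell_0=0$. Define inductively
$$K_r=\langle a_r\rangle\rtimes K_{r-1},$$
where $a_r$ has infinite order and $K_{r-1}$ reverses $a_r$ through $\ell_{r-1}$. Let $\ell_r\in H^1(K_r)$ be $1$ on $a_r$ and $0$ on $K_{r-1}$. Thus
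$$K_r=\langle a_1,\dots,a_r\mid a_ia_{i+1}a_i^{-1}=a_{i+1}^{-1},\ [a_i,a_j]=1\text{ for }|i-j|\ge2\rangle.$$
This group is torsion-free, and the $a_i^2$ generate an abelian subgroup of index $2^r$. So $K_r$ is a Bieberbach group of rank $r$. The presentation shows that it has a reversal $a_i\mapsto a_i^{-1}$.
\end{exa}

The group $K_r$ is the fundamental group of a real Bott manifold, and the next computation is standard; see Kamishima--Masuda \cite{KM}.

\begin{lem}\label{height}
For $r\ge1$, the class $\ell_r^{\,r}\in H^r(K_r)$ is nonzero.
\end{lem}
\begin{proof}
The classifying space of $K_r$ is a circle bundle over that of $K_{r-1}$, and $\ell_r$ is nonzero on the fiber. By Leray--Hirsch, $H^*(K_r)$ is a free $H^*(K_{r-1})$--module with basis $1,\ell_r$.

Let $\rho_1,\rho_2$ be the standard generators of $\Z/2*\Z/2$. The dual classes $u_1,u_2$ satisfy $u_1u_2=0$. Map $K_r$ to this group by sending $a_r$ to $\rho_1\rho_2$, and $h\in K_{r-1}$ to $\rho_2^{\ell_{r-1}(h)}$. Then $u_1$ pulls back to $\ell_r$, and $u_2$ to $\ell_r+\ell_{r-1}$. Hence $\ell_r^2=\ell_r\ell_{r-1}$, and $\ell_r^{\,r}=\ell_r\ell_{r-1}^{\,r-1}\ne0$ by induction.
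\end{proof}

\begin{exa}\label{wreath}
Let $B$ be a Bieberbach group, and let $A$ be an abelian normal subgroup with finite quotient $Q$. By the Kaloujnine--Krasner theorem, $B$ embeds in $A^Q\rtimes Q$, and so in $\Z^k\rtimes\Sym(k)$ for some $k$.

Let $Q$ act freely on a closed surface, and let $A$ act faithfully with support in a disk which is disjoint from its other $Q$--translates. This gives a faithful action of $A^Q\rtimes Q$. So every Bieberbach group acts faithfully on some closed surface, and the dependence on $b$ in Theorem~A cannot be removed.
\end{exa}

\subsection{Doubling}\label{doubling}

\begin{defn}
For a group $H$, let $W_d(H)=H^d\rtimes\langle\tau\rangle$, where $\tau$ has \emph{infinite} order and permutes the factors cyclically. We always regard $H$ as the diagonal subgroup of $H^d<W_d(H)$. The \emph{double} of $H$ is $DH=W_2(H)$.
\end{defn}

If $H$ is a Bieberbach group, then so is $W_d(H)$. If $H$ has rank $k$, the iterated double $D^jH$ has rank $2^j(k+1)-1$.

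If $H$ has a reversal, then so does $DH$. The preferred generators are $\tau$ and the preferred generators of the two factors. Inverting them all defines an automorphism, because $\tau$ and $\tau^{-1}$ act on $H\times H$ in the same way.

\begin{defn}
An inclusion $H<G$ is \emph{$N$--null} if $H_i(H)\to H_i(G)$ is zero for $1\le i\le N$.
\end{defn}

Equivalently, the restriction $H^i(G;V)\to H^i(H;V)$ is zero for $1\le i\le N$ and every $\F_2$--vector space $V$ with the trivial action. It suffices to check this for $V=\F_2$.

\begin{lem}\label{null}
If $H$ is a Bieberbach group and $2^k>N$, then $H<D^kH$ is $N$--null.
\end{lem}
\begin{proof}
A class in $H^*(DH)$ restricts to a class in $H^*(H)\otimes H^*(H)$ which is invariant under the exchange of factors. Such a class is a sum of terms $x\otimes x$ and $x\otimes y+y\otimes x$. On the diagonal these terms restrict to $x^2$ and $0$. So every class in $H^*(DH)$ restricts to a square in $H^*(H)$. By induction, every class in $H^*(D^kH)$ restricts to a $2^k$--th power. Such a power has no component in the degrees strictly between $0$ and $2^k$.
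\end{proof}

\begin{lem}\label{finite}
If $Q$ is a finite group of order $e$, then every homomorphism $\phi\colon W_{e^2}(H)\to Q$ is trivial on $H$.
\end{lem}
\begin{proof}
For $h\in H$, let $h_i$ be its copy in the $i$th factor. Since $\phi(\tau^e)=1$ we have $\phi(h_{i+e})=\phi(h_i)$. Therefore $\phi(h_1h_2\cdots h_{e^2})=\phi(h_1\cdots h_e)^e=1$.
\end{proof}

\section{Reversal in transformation groups}\label{sec3}

Throughout this section, $M$ is an $n$--manifold without boundary.

\subsection{Equivariant cohomology}

If $G$ acts on a space $X$, we write $H^*_G(X)$ for the singular cohomology of the Borel construction $EG\times_GX$. This is an algebra over $H^*(G)$. A homomorphism $H\to G$ and an equivariant map $Y\to X$ induce a ring map $H^*_G(X)\to H^*_H(Y)$. There is a natural spectral sequence of $H^*(G)$--modules
$$E_2^{p,q}=H^p(G;H^q(X))\Longrightarrow H^{p+q}_G(X),$$
and similarly for pairs. If $G$ is a Bieberbach group acting trivially on $H^*(X)$, then $E_2=H^*(G)\otimes H^*(X)$, even when $H^*(X)$ is infinite dimensional.

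We also use Poincar\'e--Alexander duality (Spanier \cite[Theorem 6.9.10]{Spanier}). For any closed subset $F\subset M$ there is an isomorphism
\begin{equation}\label{duality}
H_i(M,M-F)\cong\bar H_c^{\,n-i}(F),
\end{equation}
where the right side is Alexander--Spanier cohomology with compact supports, and depends only on the space $F$. Since the coefficients are $\F_2$, this isomorphism is natural under homeomorphisms of the pair $(M,F)$ and under inclusions of open subsets of $M$.

\subsection{Pairs of points}

Let $C(M)=M\times M-\Delta$ be the space of ordered pairs of distinct points. An action of $G$ on $M$ induces an action of $G\times\Z/2$ on $C(M)$, in which $\Z/2$ exchanges the two points. Let $t\in H^1(G\times\Z/2)$ be the projection to the second factor.

\begin{defn}
The action of $G$ on $M$ has \emph{height less than $N$} if $t^N=0$ in $H^*_{G\times\Z/2}(C(M))$.
\end{defn}

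The trivial group has height less than $2n+1$, because $\Z/2$ acts freely on the $2n$--manifold $C(M)$. The next lemma transfers this kind of bound to groups without involutions.

\begin{lem}\label{reversal}
Let $G$ act on $M$ with height less than $N$. Suppose that $H<G$ reverses $s\in G$ through $\ell$. Then $\ell^N=0$ in $H^*_H(M-\Fix(s))$.
\end{lem}
\begin{proof}
The open set $M-\Fix(s)$ is $H$--invariant, since $\Fix(s)=\Fix(s^{-1})$. Define
$$\psi\colon H\to G\times\Z/2,\qquad \psi(h)=(s^{\ell(h)}h,\ \ell(h)).$$
This is a homomorphism. Indeed, $s$ commutes with the kernel of $\ell$, and if $\ell(h)=\ell(h')=1$ then $(sh)(sh')=ss^{-1}hh'=hh'$. Define also
$$f\colon M-\Fix(s)\to C(M),\qquad f(x)=(x,sx).$$
If $\ell(h)=0$, then $\psi(h)f(x)=(hx,hsx)=f(hx)$. If $\ell(h)=1$, then $\psi(h)$ exchanges the two points and applies $sh$, so
$$\psi(h)f(x)=(shsx,shx)=(hx,shx)=f(hx).$$
Hence $(\psi,f)$ induces a ring map $H^*_{G\times\Z/2}(C(M))\to H^*_H(M-\Fix(s))$. It takes $t$ to $\ell$.
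\end{proof}

\begin{cor}\label{fixed}
Let $G$ act on $M$ with height less than $N$. Suppose that $H<G$ reverses each of $s_1,\dots,s_k$ through $\ell$, and let $L=\langle s_1,\dots,s_k\rangle$. Then:
\begin{enumerate}
\item $\ell^{kN}=0$ in $H^*_H(M-\Fix(L))$;
\item if $\ell^N\ne0$ in $H^*(H)$, then $\Fix(H)\subset\Fix(L)$.
\end{enumerate}
\end{cor}
\begin{proof}
The set $V=M-\Fix(L)$ is the union of the invariant open sets $V_i=M-\Fix(s_i)$. By Lemma~\ref{reversal}, the class $\ell^N$ lifts to each $H^*_H(V,V_i)$. The product of the $k$ lifts lies in $H^*_H(V,V)=0$. This proves (1).

If $H$ fixes a point of $V_i$, then restriction to that point shows that $\ell^N=0$ in $H^*(H)$. This proves (2).
\end{proof}

Note that the hypothesis in (2) does not depend on $k$. This is what will allow us to close up a cycle of reversals.

\subsection{Restricting from an iterated double}

To apply Corollary~\ref{fixed} we need actions of bounded height, and a reason why a power of $\ell$ should \emph{not} vanish on the complement of a fixed set. Doubling supplies both.

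\begin{conv}\label{cases}
We work in one of two cases.
\begin{itemize}
\item In the \emph{general case}, $M$ is arbitrary, $N=2n+1$ and $j=2N\lceil\log_2(N+1)\rceil$.
\item In the \emph{acyclic case}, $M$ is acyclic, $N=n$ and $j=\lceil\log_2(n+1)\rceil$.
\end{itemize}
In either case we write $\widehat G=D^jG$, so that $G<\widehat G$.
\end{conv}

\begin{prop}\label{key}
Let $G$ be a Bieberbach group, and let $\widehat G$ act homologically trivially on $M$. Then:
\begin{enumerate}
\item the action of $G$ has height less than $N$;
\item if $U=M-\Fix(\widehat G)$ is nonempty, then $H^*(G)\to H^*_G(U)$ is injective.
\end{enumerate}
\end{prop}

We prove this in the next two subsections. The acyclic case is needed only for the polynomial bounds in Theorems A and B.

\subsection{The general case}

\begin{lem}\label{unipotent}
Let $L_0<\dots<L_k$ be a chain of $1$--null inclusions. Suppose that $L_k$ acts on an $\F_2$--vector space $V$, preserving a filtration $0=V_0\subset\dots\subset V_{k+1}=V$ and acting trivially on each $V_{i+1}/V_i$. Then $L_0$ acts trivially on $V$.
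\end{lem}
\begin{proof}
Suppose $k\ge1$. The map $g\mapsto(g-1)|_{V_2}$ is a homomorphism from $L_k$ to the $\F_2$--vector space $\Hom(V_2/V_1,V_1)$, so it vanishes on $L_{k-1}$. For this subgroup we may omit $V_1$ from the filtration. The lemma follows by induction.
\end{proof}

\begin{lem}\label{untwist}
Let $L_0<\dots<L_N$ be a chain of $N$--null inclusions of Bieberbach groups. Suppose that $L_N$ acts on a nonempty space $X$, that it acts trivially on $H^*(X)$, and that $H^q(X)=0$ for $q\ge N$. Then:
\begin{enumerate}
\item the restriction $H^N_{L_N}(X)\to H^N_{L_0}(X)$ is zero;
\item $H^*(L_0)\to H^*_{L_0}(X)$ is injective.
\end{enumerate}
\end{lem}
\begin{proof}
Restriction from $L_i$ to $L_{i-1}$ induces a map of spectral sequences. It is the identity on $E_2^{0,*}=H^*(X)$, and is zero on $E_2^{p,*}$ for $1\le p\le N$.

(1) Let $\mathcal F^p$ be the filtration of $H^N_{L_i}(X)$ with $\mathcal F^p/\mathcal F^{p+1}=E_\infty^{p,N-p}$. Since $H^N(X)=0$, every class lies in $\mathcal F^1$. For $1\le p\le N$, restriction is zero on $E_\infty^{p,N-p}$, so it takes $\mathcal F^p$ into $\mathcal F^{p+1}$. After $N$ restrictions, every class lies in $\mathcal F^{N+1}=0$.

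(2) For each $L_i$, the page $E_2$ is generated over $H^*(L_i)$ by the column $E_2^{0,*}$. So the differentials $d_2,\dots,d_r$ vanish identically as soon as they vanish on this column. In particular, if they vanish for $L_i$, they vanish for $L_{i-1}$.

Suppose that $2\le r\le N$, and that $d_2,\dots,d_{r-1}$ vanish for $L_i$. Then $E_r=E_2$ for both $L_i$ and $L_{i-1}$. By naturality, the differential $d_r$ for $L_{i-1}$ on the column $E_2^{0,*}$ factors through the restriction map on $E_2^{r,*}$, which is zero. So $d_2,\dots,d_r$ vanish for $L_{i-1}$.

By induction, $d_2,\dots,d_N$ vanish for $L_0$. The higher differentials vanish because only the rows $0\le q<N$ are nonzero. Thus $H^*(L_0)$ injects into $H^*(L_0)\otimes H^0(X)=E_\infty^{*,0}\subset H^*_{L_0}(X)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key} in the general case]
By Lemma~\ref{null} there is a chain of $N$--null inclusions of Bieberbach groups
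$$G=L_0<L_1<\dots<L_{2N}=\widehat G.$$

(1) The group $\widehat G$ acts trivially on $H_*(M\times M)$ by the K\"unneth formula. Applying \eqref{duality} twice gives
\begin{equation}\label{thom}
H_i(M\times M,C(M))\cong\bar H_c^{\,2n-i}(\Delta)\cong H_{i-n}(M),
\end{equation}
so it acts trivially on these groups too. By the exact sequence of the pair, $H^*(C(M))$ is an extension of one trivial module by another. By Lemma~\ref{unipotent}, $L_{2N-1}$ acts trivially on $H^*(C(M))$.

Let $X=C(M)/(\Z/2)$. This is a $2n$--manifold, so $H^q(X)=0$ for $q\ge N$. For $q<N$, the spectral sequence of the covering $C(M)\to X$ gives $H^q(X)$ an invariant filtration with $q+1\le N$ steps. Its quotients are subquotients of the groups $H^p(\Z/2;H^{q-p}(C(M)))$, on which $L_{2N-1}$ acts trivially. By Lemma~\ref{unipotent} again, $L_N$ acts trivially on $H^*(X)$.

Since $\Z/2$ acts freely, $H^*_{L_i\times\Z/2}(C(M))=H^*_{L_i}(X)$, naturally in $L_i$. The class $t^N$ for $L_0$ is the restriction of the class $t^N$ for $L_N$. So it is zero by Lemma~\ref{untwist}(1).

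(2) The group $\widehat G$ acts as the identity on the closed set $F=\Fix(\widehat G)$. By \eqref{duality} it acts trivially on $H_*(M,U)$. By the exact sequence of the pair, $H^*(U)$ is an extension of one trivial module by another, so $L_{2N-1}$ acts trivially on it. Since $H^q(U)=0$ for $q>n$, we may apply Lemma~\ref{untwist}(2) to $U$.
\end{proof}

\subsection{The acyclic case}

\begin{proof}[Proof of Proposition~\ref{key} in the acyclic case]
By Lemma~\ref{null}, the inclusion $G<\widehat G$ is $n$--null.

(1) By \eqref{thom}, the cohomology of the pair $(M\times M,C(M))$ is one dimensional, in degree $n$. So for each $L<\widehat G$ there is a Thom class for $L\times\Z/2$. Since $M\times M$ is acyclic, its image is a class $e_L\in H^n(L\times\Z/2)$, which generates the kernel of
$$H^*(L\times\Z/2)\to H^*_{L\times\Z/2}(C(M)).$$
These classes are compatible with restriction. Write $e_{\widehat G}=\sum_{i=0}^n w_it^{n-i}$ with $w_i\in H^i(\widehat G)$. When $L$ is trivial the kernel is nonzero, because $C(M)/(\Z/2)$ is a manifold. Hence $w_0=1$. The other $w_i$ restrict to zero on $G$, so $e_G=t^n$.

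(2) Let $F=\Fix(\widehat G)$, and let $Y$ be a closed flat manifold with fundamental group $\widehat G$. The Borel construction $E=\widetilde Y\times_{\widehat G}M$ is a manifold, and contains $Y\times F$ as a closed subset. Let $O\subset Y$ be an open ball. By \eqref{duality}, the map
$$H_*(M,U)=H_*(O\times M,O\times U)\to H_*(E,E-Y\times F)$$
is identified with $\bar H^*_c(O\times F)\to\bar H^*_c(Y\times F)$. This is injective, by the K\"unneth formula. Dually, $H^*_{\widehat G}(M,U)\to H^*(M,U)$ is surjective.

Now $H^q(M,U)=0$ unless $1\le q\le n$, since $M$ is connected and $U$ is nonempty. By Leray--Hirsch, $H^*_G(M,U)$ is generated over $H^*(G)$ by the restrictions of classes in $H^q_{\widehat G}(M,U)$ with $1\le q\le n$. The image of such a generator in $H^q_G(M)=H^q(G)$ is restricted from $H^q(\widehat G)$, and is therefore zero. So $H^*_G(M,U)\to H^*(G)$ is zero, and the exact sequence of the pair finishes the proof.
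\end{proof}

\section{A Bieberbach group which does not act}\label{sec4}

Fix $n$, and let $N$ and $j$ be as in either case of Convention~\ref{cases}. Put $J=2^j$.

\subsection{Four groups}

Let $K=K_N$ with its class $\ell=\ell_N$, and let $H=K_{N^2}$ with its class $\lambda=\ell_{N^2}$. By Lemma~\ref{height},
$$\ell^N\ne0\quad\text{and}\quad\lambda^{N^2}\ne0.$$
We write $\sigma$ for the reversal of $K$, and also for that of $\widehat H$. Consider four Bieberbach groups, indexed by $\Z/4$:
$$G_0=\widehat H,\qquad G_1=K^J,\qquad G_2=K,\qquad G_3=K.$$
We make each of them act on the next, by homomorphisms $\alpha_i\colon G_i\to\Aut(G_{i+1})$.

If a group $L$ acts by automorphisms on a group $R$, then $DL$ acts on $R\times R$: the factors act on the factors, and $\tau$ exchanges them. Start with the action $h\mapsto\sigma^{\lambda(h)}$ of $H$ on $K$, and double it $j$ times. This defines $\alpha_0$. It has the following properties:
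\begin{itemize}
\item every element of $G_0$ permutes the factors of $K^J$, and applies $\sigma$ to some of them;
\item every preferred generator of $G_0$ acts with order at most $2$;
\item an element $h$ of the diagonal subgroup $H$ acts by $\sigma^{\lambda(h)}$ on each factor.
\end{itemize}
The other three actions are
$$\alpha_1(k_1,\dots,k_J)=\sigma^{\ell(k_1)+\dots+\ell(k_J)},\qquad
\alpha_2(k)=\sigma^{\ell(k)},\qquad \alpha_3(k)=\sigma^{\ell(k)}.$$

Let $P_{i+1}<\Aut(G_{i+1})$ be the image of $\alpha_i$. Then $P_1$ is finite, and $P_0,P_2,P_3$ have order $2$. Moreover,
\begin{equation}\label{invariant}
\alpha_i(p(g))=\alpha_i(g)\quad\text{for all }p\in P_i\text{ and }g\in G_i.
\end{equation}
For $i=0$ this follows from the second property above. For $i=1$ it follows from the first property and the identity $\ell\circ\sigma=\ell$. For $i=2,3$ it follows from this identity alone.

\subsection{Construction of the group}

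\begin{lem}\label{cycle}
There is a Bieberbach group $G$ of rank $J(N^2+N+1)+2N$ which contains $G_0,\dots,G_3$ as subgroups, in such a way that
$$gyg^{-1}=\alpha_i(g)(y)\quad\text{for all }i\in\Z/4,\ g\in G_i,\ y\in G_{i+1}.$$
\end{lem}
\begin{proof}
The free product $P_0*P_2$ is infinite dihedral. So
$$(P_0*P_2)\times\prod_{i\in\Z/4}(G_i\rtimes P_i)$$
is finitely generated and virtually abelian, of rank $1+(J(N^2+1)-1)+JN+2N$. Write its elements as $(w;(g_i,p_i)_i)$. Let $G$ be the set of elements such that
\begin{itemize}
\item $p_{i+1}=\alpha_i(g_i)$ for every $i$, and
\item the image of $w$ in $P_0\times P_2$ is $(p_0,p_2)$.
\end{itemize}
By \eqref{invariant}, the map $(g_i,p_i)\mapsto\alpha_i(g_i)$ is a homomorphism. Each condition therefore equates two homomorphisms to a finite group, and $G$ is a subgroup of finite index.

Consider an element of $G$ of finite order. Then $w$ is conjugate into $P_0$ or $P_2$, so $p_2=1$ or $p_0=1$. Whenever $p_i=1$, the element $g_i\in G_i$ has finite order, so $g_i=1$ and $p_{i+1}=1$. Going around the cycle, we find that all the $g_i$ and $p_i$ are trivial. Now $w$ is conjugate into a free factor and has trivial image in $P_0\times P_2$, so $w=1$. Thus $G$ is torsion-free.

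Embed $G_i$ in $G$ by sending $g$ to the element with
$$g_i=g,\qquad p_{i+1}=\alpha_i(g),\qquad
w=\begin{cases}\alpha_i(g)&\text{if $i$ is odd}\\1&\text{if $i$ is even,}\end{cases}$$
and all other entries trivial. Conjugate the image of $y\in G_{i+1}$ by the image of $g\in G_i$. In the factor $G_{i+1}\rtimes P_{i+1}$, this changes $(y,1)$ to $(\alpha_i(g)(y),1)$. In every other factor, including $P_0*P_2$, one of the two images is trivial, so nothing changes. By \eqref{invariant}, the result is the image of $\alpha_i(g)(y)$.
\end{proof}

\subsection{Fixed sets}

\begin{prop}\label{trivial}
Let $M$ be an $n$--manifold without boundary, assumed acyclic in the acyclic case. Let $G$ be as in Lemma~\ref{cycle}. In every homologically trivial action of $\widehat G$ on $M$, the subgroup $G_0$ acts trivially.
\end{prop}
\begin{proof}
By Proposition~\ref{key}(1), the action of $G$ has height less than $N$.

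Let $K'\cong K$ be the first factor of $G_1$. Each of the groups $K',G_2,G_3$ is a copy of $K$, and reverses through $\ell$ the preferred generators of $G_2,G_3,G_0$ respectively. Since $\ell^N\ne0$, Corollary~\ref{fixed}(2) gives
$$\Fix(K')\subset\Fix(G_2)\subset\Fix(G_3)\subset\Fix(G_0).$$
So $U=M-\Fix(G_0)$ is contained in $M-\Fix(K')$.

The subgroup $H<G_0$ reverses the $N$ generators of $K'$ through $\lambda$. By Corollary~\ref{fixed}(1), the class $\lambda^{N^2}$ vanishes in $H^*_H(M-\Fix(K'))$. As $U$ is $H$--invariant, it also vanishes in $H^*_H(U)$.

On the other hand, $G_0=\widehat H$ acts homologically trivially, and $\lambda^{N^2}\ne0$ in $H^*(H)$. By Proposition~\ref{key}(2), the set $U$ must be empty.
\end{proof}

\begin{thmA}
For all $n,b$ there is a Bieberbach group with no faithful action of type $(n,b)$. Moreover, there is a Bieberbach group of rank at most $4(n+1)^4-2$ with no faithful action on an acyclic manifold of dimension at most $n$.
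\end{thmA}
\begin{proof}
Given an action on a manifold of dimension at most $n$, restrict it to the interior, and take the product with the trivial action on a Euclidean space. This changes neither the kernel nor the action on homology. So we need only consider $n$--manifolds $M$ without boundary.

Construct $\widehat G$ in the general case. Let $e$ be the order of $\GL(b,\F_2)$, and let $B=W_{e^2}(\widehat G)$. In any action of $B$ of type $(n,b)$, the subgroup $\widehat G$ acts homologically trivially; when $b(M)\le b$ this follows from Lemma~\ref{finite}. By Proposition~\ref{trivial}, the action is not faithful.

For the second assertion, construct $\widehat G$ in the acyclic case and let $B=\widehat G$. Every action on an acyclic manifold is homologically trivial, so Proposition~\ref{trivial} applies. Here $N=n$ and $J\le2n$, so the rank of $B$ is
\begin{equation}\label{rank}
J\bigl(J(n^2+n+1)+2n+1\bigr)-1\le4n^4+4n^3+8n^2+2n-1,
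\end{equation}
which is less than $4(n+1)^4-2$.
\end{proof}

\section{Congruence subgroups of $\SL(m,\Z)$}\label{sec5}

\subsection{Torsion-free overgroups}

Let $\Gamma(q)$ denote the kernel of the map $\GL(m,\Z)\to\GL(m,\Z/q)$. Recall that $\Gamma(3)$ is torsion-free, by Minkowski.

\begin{lem}\label{selberg}
If $B<\GL(m,\Z)$ is a Bieberbach group, then $B\,\Gamma(q)$ is torsion-free for some $q$.
\end{lem}
\begin{proof}
Choose an abelian normal subgroup $A$ of finite index $e$ in $B$, with $A<\Gamma(3)$. Let $A'=\{a^e\mid a\in A\}$. Every abelian subgroup of $\GL(m,\Z)$ is closed in the congruence topology; this goes back to Chevalley, and can be found in Segal \cite[Chapter 4]{Segal}. Since $A'$ has finite index in $B$, there is therefore a multiple $q$ of $3$ with $B\cap\Gamma(q)<A'$.

Suppose that $g\gamma$ has prime order $p$, where $g\in B$ and $\gamma\in\Gamma(q)$. Then $g\notin A$, because $\Gamma(3)$ is torsion-free. But $g^p\in B\cap\Gamma(q)$, so $g^p=a^e$ for some $a\in A$. Thus $g$ has order $p$ in $B/A$, and $p$ divides $e$. The elements $a$ and $gag^{-1}$ of the free abelian group $A$ have the same $e$th power, so they are equal. It follows that $(ga^{-e/p})^p=1$. Since $B$ is torsion-free, $g=a^{e/p}\in A$, which is a contradiction.
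\end{proof}

\subsection{Finiteness of actions}

We use Margulis' normal subgroup theorem \cite{Margulis} in the following form: in an arithmetic subgroup of a connected almost $\Q$--simple group of real rank at least $2$, every infinite normal subgroup has finite index.

\begin{thmB}
For all $n,b$ and all sufficiently large $m$, there is a torsion-free congruence subgroup of $\SL(m,\Z)$ whose actions of type $(n,b)$ all have finite image. Moreover, if $m\ge4(n+1)^4$, there is a torsion-free congruence subgroup of $\SL(m,\Z)$ whose actions on $\Sph^{n-1}$, and on acyclic manifolds of dimension at most $n$, all have finite image.
\end{thmB}
\begin{proof}
Let $B$ be the corresponding group from Theorem~A, let $k$ be its rank, and let $m\ge k+2$. Embed $B$ in $\SL(m,\Z)$ as in Section~\ref{basic}. By Lemma~\ref{selberg}, there is a $q$ for which the congruence subgroup
$$\Gamma=B\,\Gamma(q)\cap\SL(m,\Z)$$
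is torsion-free.

An action on $\Sph^{n-1}$ cones off to an action on $\R^n$ with the same kernel. So by Theorem~A, the kernel of each of the actions of $\Gamma$ in question contains a nontrivial element of $B$. The kernel is therefore infinite, and has finite index by Margulis' theorem.
\end{proof}

For $n=3$ in the acyclic case we have $J=4$, and the rank in \eqref{rank} is $235$. This gives the value $m=237$ mentioned in the introduction.

\begin{rmk}
We may replace $q$ by any multiple, so the subgroups in Theorem~B can be chosen to have arbitrarily large index. However, the method does not reach every congruence subgroup. If $p$ is an odd prime, then $\Gamma(p)$ is residually a finite $p$--group. None of its nontrivial elements is conjugate to its inverse, and Lemma~\ref{reversal} gives no information about it.
\end{rmk}

\begin{qn}
Does Theorem~B hold with $\Gamma=\Gamma(3)$? Can the bound $4(n+1)^4$ be replaced by a linear one?
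\end{qn}

\section{Other lattices}\label{sec6}

\subsection{Lattices of large rank}

\begin{thmC}
For all $n,b$ there is an integer $r$ with the following properties.
\begin{enumerate}
\item Every connected almost $\Q$--simple algebraic $\Q$--group of $\Q$--rank at least $r$ has a torsion-free arithmetic subgroup whose actions of type $(n,b)$ all have finite image.
\item If $p,q\ge r$, then $\SO(p,q)$ has a torsion-free cocompact lattice whose actions of type $(n,b)$ all have finite image.
\end{enumerate}
\end{thmC}
\begin{proof}
Let $B$ be a Bieberbach group with no faithful action of type $(n,b)$. By Section~\ref{basic} and Example~\ref{wreath}, we can choose $r\ge9$ so that $B$ embeds both in $\SL(r,\Z)$ and in $\Z^r\rtimes\Sym(r)$.

It suffices to embed $B$ in an arithmetic group $\Lambda$ of the required kind, possibly with torsion. Indeed, $\Lambda$ embeds in some $\GL(m,\Z)$, so by Lemma~\ref{selberg} it has a torsion-free subgroup of finite index containing $B$. Margulis' theorem then applies as in the proof of Theorem~B.

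(1) Let $\mathbf G$ be the given group. By Borel--Tits \cite[Th\'eor\`eme 7.2]{BT}, it contains a $\Q$--split semisimple subgroup whose roots are the nonmultipliable $\Q$--roots of $\mathbf G$. These form an irreducible root system of rank at least $r$, whose Dynkin diagram therefore contains $A_{r-1}$. So there is a $\Q$--homomorphism $\SL_r\to\mathbf G$ with finite kernel. It is injective on the torsion-free group $B$, and it takes $\SL(r,\Z)$ into an arithmetic subgroup of $\mathbf G(\Q)$; see Borel \cite[Section 7]{Borel}.

(2) Let $\Lambda$ be the special orthogonal group over $\Z[\sqrt2]$ of the form
$$x_1^2+\dots+x_p^2-\sqrt2\,(y_1^2+\dots+y_q^2).$$
The Galois conjugate form is definite, so $\Lambda$ is a cocompact arithmetic lattice in $\SO(p,q)$; see \cite[Section 8]{Borel}. The matrix
$$\begin{pmatrix}3+2\sqrt2&4+2\sqrt2\\2+2\sqrt2&3+2\sqrt2\end{pmatrix}$$
preserves $x^2-\sqrt2\,y^2$, and has determinant $1$ and infinite order. Let one copy of it act on each of the planes $(x_i,y_i)$ with $i\le r$. Together with the permutations of these planes, the $r$ copies generate a subgroup $\Z^r\rtimes\Sym(r)$ of $\Lambda$. This subgroup contains $B$.
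\end{proof}

\subsection{Lattices of rank one}

In rank one there is no normal subgroup theorem, but Theorem~A still excludes faithful actions.

\begin{exa}
McReynolds \cite{McReynolds} showed that every closed flat manifold is diffeomorphic to a cusp cross-section of a complete hyperbolic manifold of finite volume. Cusp subgroups inject. So for all $n,b$ there is a hyperbolic manifold of finite volume whose fundamental group has no faithful action of type $(n,b)$.
\end{exa}

\begin{thebibliography}{99}

\bibitem{BDH} G Baumslag, E Dyer, A Heller, \emph{The topology of discrete groups}, J. Pure Appl. Algebra 16 (1980).

\bibitem{Borel} A Borel, \emph{Introduction aux groupes arithm\'etiques}, Hermann (1969).

\bibitem{BT} A Borel, J Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES 27 (1965).

\bibitem{BV} M\,R Bridson, K Vogtmann, \emph{Actions of automorphism groups of free groups on homology spheres and acyclic manifolds}, Comment. Math. Helv. 86 (2011).

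\bibitem{BDZ} A Brown, D Damjanovi\'c, Z Zhang, \emph{$C^1$ actions on manifolds by lattices in Lie groups}, Compos. Math. 158 (2022).

\bibitem{BFH} A Brown, D Fisher, S Hurtado, \emph{Zimmer's conjecture for actions of $\SL(m,\Z)$}, Invent. Math. 221 (2020).

\bibitem{CF} D Calegari, M\,H Freedman, \emph{Distortion in transformation groups}, with an appendix by Y de Cornulier, Geom. Topol. 10 (2006).

\bibitem{Charlap} L\,S Charlap, \emph{Bieberbach groups and flat manifolds}, Springer (1986).

\bibitem{DH} B Deroin, S Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups}, arXiv:2008.10687.

\bibitem{Fisher} D Fisher, \emph{Groups acting on manifolds: around the Zimmer program}, in ``Geometry, rigidity, and group actions'', Univ. Chicago Press (2011).

\bibitem{FH} J Franks, M Handel, \emph{Distortion elements in group actions on surfaces}, Duke Math. J. 131 (2006).

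\bibitem{Higman} G Higman, \emph{A finitely generated infinite simple group}, J. London Math. Soc. 26 (1951).

\bibitem{KM} Y Kamishima, M Masuda, \emph{Cohomological rigidity of real Bott manifolds}, Algebr. Geom. Topol. 9 (2009).

\bibitem{LeRoux} F Le Roux, \emph{Free planar actions of the Klein bottle group}, Geom. Topol. 15 (2011).

\bibitem{MR} K Mann, C Rosendal, \emph{Large scale geometry of homeomorphism groups}, Ergodic Theory Dynam. Systems 38 (2018).

\bibitem{MS} L\,N Mann, J\,C Su, \emph{Actions of elementary $p$--groups on manifolds}, Trans. Amer. Math. Soc. 106 (1963).

\bibitem{Margulis} G\,A Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer (1991).

\bibitem{Mather} J\,N Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971).

\bibitem{McReynolds} D\,B McReynolds, \emph{Controlling manifold covers of orbifolds}, Math. Res. Lett. 16 (2009).

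\bibitem{Polterovich} L Polterovich, \emph{Growth of maps, distortion in groups and symplectic geometry}, Invent. Math. 150 (2002).

\bibitem{Segal} D Segal, \emph{Polycyclic groups}, Cambridge Univ. Press (1983).

\bibitem{Spanier} E\,H Spanier, \emph{Algebraic topology}, McGraw--Hill (1966).

\bibitem{Weinberger} S Weinberger, \emph{Some remarks inspired by the $C^0$ Zimmer program}, in ``Geometry, rigidity, and group actions'', Univ. Chicago Press (2011).

\bibitem{Witte} D Witte, \emph{Arithmetic groups of higher $\Q$--rank cannot act on $1$--manifolds}, Proc. Amer. Math. Soc. 122 (1994).

\bibitem{Ye} S Ye, \emph{A survey of topological Zimmer's program}, preprint (2020).

\end{thebibliography}

\end{document}
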